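\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[letterpaper,margin=1.3in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sN}{\mathcal N}
\newcommand{\sT}{\mathsf T}
\newcommand{\ep}{\varepsilon}
\newcommand{\eb}{\bar\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\begin{document}
\title[Bounded curvature concentration]{Removing the smallness assumption on curvature concentration along Ricci flow}
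\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Ricci flow stays smooth while its curvature concentration, the scale-invariant integral of $|\Rm|^{n/2}$, is locally small. We show that in dimensions $n\geq5$ smallness can be replaced by boundedness: a closed Ricci flow whose curvature concentration is bounded up to a finite time either extends smoothly or shrinks to a point. This is the Ricci flow analogue of the Escauriaza--Seregin--\v Sver\'ak theorem. Nothing is assumed about the scalar curvature or the blow-up rate. The main step is to prove that a tree of Ricci-flat ALE bubbles cannot pinch off in finite time. It uses a \L ojasiewicz-type inequality for such trees, which we derive from a recent path selection theorem of OpenAI.
\end{abstract}

\maketitle

Mathematics Subject Classification: \textbf{53E20}.

\section{Introduction}

Chan--Chen--Lee \cite{CCL} and Chan--Huang--Lee \cite{CHL} proved that a metric flows for a definite time, with scale-invariant estimates, when its local curvature concentration $\int|\Rm|^{n/2}$ is small compared with its local entropy. Later work has concentrated on removing their auxiliary hypotheses: the lower scalar curvature bound in Martens \cite{Martens}, the lower Ricci bound in Lee--Lee \cite{LL}, and the upper volume bound in \cite{Vol}. Smallness is essential in all these arguments. It is also essential in Ye's criterion \cite{Ye} for continuing a given flow.

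Large critical norms are understood when they involve an integral in time. By Wang \cite{Wang} and Di Matteo \cite{DM}, a closed flow extends if $\Rm\in L^q_tL^p_x$ with $n/p+2/q=2$ and $q<\infty$. Such a norm is automatically small on short time intervals. This fails at the endpoint $(p,q)=(n/2,\infty)$, and the shrinking sphere shows that the same conclusion is false there (see \cite[Remark 2.11]{DM}). We prove that extinction of the whole manifold is the only obstruction.

\begin{thm}\label{main}
Let $(M^n,g(t))$, $t\in[0,T)$, $T<\infty$, be a Ricci flow on a closed connected manifold of dimension $n\geq5$. Suppose that
\begin{equation}\label{bound}
\Lambda:=\sup_{0\leq t<T}\int_M|\Rm|_{g(t)}^{\frac n2}\,dV_{g(t)}<\infty.
\end{equation}
Then exactly one of the following holds:
\begin{enumerate}[(i)]
\item the flow extends smoothly past $T$;
\item $\diam(M,g(t))\leq C\sqrt{T-t}$ for some constant $C$.
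\end{enumerate}
\end{thm}

Some comments on the statement are in order.
\begin{itemize}
\item For the Navier--Stokes equations, the corresponding endpoint is the $L^\infty_tL^3_x$ theorem of Escauriaza--Seregin--\v Sver\'ak \cite{ESS}. As they do, we blow up at the final time and propagate flatness backwards. For Ricci flow this only shows that a singularity is modelled on a flat cone $\R^n/\Gamma$. Ricci-flat bubbles could still be vanishing at its vertex, and most of the paper is spent ruling this out.
\item The exponent $n/2$ is borderline. Asymptotically conical shrinkers model singularities of closed flows \cite{Sto}, and along their flows the curvature is locally bounded in $L^p$ for every $p<n/2$.
\item The closest earlier results assume bounded scalar curvature. In dimension four this implies \eqref{bound} and convergence to an orbifold, by Bamler--Zhang \cite{BZ} and Simon \cite{Simon}, and smooth extension was recently proved by OpenAI \cite{OA1}. In high dimensions a scalar curvature bound alone does not prevent singularities \cite{OA3}.
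\end{itemize}

As an application, \eqref{bound} becomes a continuation criterion whenever extinction can be excluded. The round sphere shows that the constant in (b) is sharp.

\begin{cor}\label{cor}
A flow as in Theorem \ref{main} extends smoothly past $T$ in each of the following cases:
\begin{enumerate}[(a)]
\item $\Vol(M,g(t))$ does not tend to zero;
\item $R\leq a/(T-t)$ near $T$ for some $a<n/2$, for instance if $R$ is bounded;
\item $M$ carries no metric of positive scalar curvature.
\end{enumerate}
\end{cor}

Two intermediate results may be of independent interest. Theorem \ref{tree} says that the renormalized Einstein--Hilbert functional satisfies $|E|=o(\|\Rc\|_{L^2})$ near any tree of Ricci-flat ALE spaces, with no stability or integrability assumption. Proposition \ref{size} says that the outermost bubble keeps its size while the flow stays close to a flat cone.

The plan of following the outermost bubble by means of a renormalized energy is taken from \cite{OA1}. The plan of proving a tree inequality with complex neck lengths and path selection is taken from its four-dimensional companion \cite{OA2}. We use the path selection theorem of that preprint (Theorem \ref{path} below) without reproving it. Our setting requires three changes. First, without a scalar curvature bound the bubbles are not known to be Ricci-flat. We prove that they are, by induction on the energy, after subtracting a smooth orbifold flow to make Perelman's functional almost monotone. Second, for $n>4$ the $L^2$ norm of $\Rc$ does not control the scale-invariant norm of \cite{OA2} on small bubbles, so a stronger form of the tree inequality is needed. Third, we obtain the asymptotic expansions in the neck lengths from a monodromy argument that works in every dimension.

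Two problems are left open.

\smallskip
\textbf{Question 1:} Does Theorem \ref{main} hold for $n=4$?
\smallskip

Our proof does not cover this case, since it needs a decay rate strictly between $n/2$ and $n-2$.

\smallskip
\textbf{Question 2:} At a singular time that is not an extinction time, must $\int_M|\Rm|^{n/2}$ grow at least like $|\log(T-t)|$?
\smallskip

Section \ref{limits} describes the blow-up limits of a flow satisfying \eqref{bound}. Section \ref{trees} proves the tree inequality and does not involve the flow. Section \ref{cones} treats flows close to a flat cone, and Section \ref{proofs} proves Theorem \ref{main} and Corollary \ref{cor}.

\section{Limits with bounded curvature concentration}\label{limits}

Throughout the paper $n\geq5$, the letter $\Gamma$ denotes a finite subgroup of $O(n)$ acting freely on the sphere, and $C_\Gamma=(\R^n/\Gamma,g_E)$. Tensors on $C_\Gamma$ are identified with their equivariant lifts. The \emph{energy} of a set is the integral of $|\Rm|^{n/2}$ over it.

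Here and in Section \ref{cones}, $g(t)$ is a flow satisfying \eqref{bound}, and constants may depend on it. We only consider times $t\geq T/2$ and scales below a small constant. Let $\rho(x,t)$ be the supremum of all $r$ such that $|\Rm|\leq r^{-2}$ on $B_t(x,r)$. It is $1$-Lipschitz in $x$. We use the following known estimates.
\begin{enumerate}[(A)]
\item $R\geq-C$, and $\|\phi\|_{2n/(n-2)}^2\leq C\int(4|\nabla\phi|^2+R\phi^2)+C'\int\phi^2$ \cite{YeS}. By H\"older's inequality the last term can be absorbed when the support of $\phi$ has small volume.
\item $\Vol B_t(x,r)\leq Cr^n$ \cite[Theorem 8.1]{Bam1}, and $\Vol B_t(x,r)\geq cr^n$ if $r\leq\rho(x,t)$ \cite{Per}.
\item If $\rho(x,t)\geq r$, then $|\Rm|\leq Cr^{-2}$ on $B_t(x,cr)\times[t-cr^2,t]$. This is Bamler's backward pseudolocality theorem \cite{Bam2}. Shi's estimates then bound all derivatives.
\item Let $d\nu=(4\pi\tau)^{-n/2}e^{-f}dV$ be the conjugate heat kernel measure at time $t-\tau$ based at $(x,t)$. Then $f\geq-C$ \cite[Theorem 7.1]{Bam1} and $\operatorname{Var}_\nu\phi\leq2\tau\int|\nabla\phi|^2d\nu$ \cite{HN}. For each set $B$ of positive measure, $x\mapsto\sqrt{-\log\nu(B)}$ is $\tau^{-1/2}$-Lipschitz \cite{Zhang}. The entropy $\mathcal W=\int(\tau(|\nabla f|^2+R)+f-n)\,d\nu$ is nonpositive, and $\mathcal W\geq-c_n$ implies $\rho(x,t)\geq c_n\sqrt\tau$ \cite[Proposition 5.2, Theorem 10.2]{Bam1}.
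\end{enumerate}

\begin{lem}\label{conc}
There is $e_0>0$ such that $B_t(x,Cr)$ has energy at least $e_0$ whenever $\rho(x,t)\leq r$. Moreover, $\Vol B_t(x,r)\geq cr^n$ for all $x$ and all $r\leq\diam(M,g(t))$.
\end{lem}

\begin{proof}
Point picking gives $y\in B_t(x,Cr)$ with $K=|\Rm|(y)\geq(2r)^{-2}$ and $|\Rm|\leq4K$ on $B_t(y,K^{-1/2})$. By (B) and (C) this ball has a definite energy. Hence $\{\rho\leq r\}$ is covered by at most $\Lambda/e_0$ balls of radius $Cr$. A minimizing geodesic of length $r/4$ therefore contains a point with $\rho\geq cr$, and (B) gives the volume bound.
\end{proof}

For the rest of this section and in Section \ref{cones} we assume that $\diam(M,g(t))\geq c$. A \emph{blow-up sequence} $g_i(t)$ is a sequence of parabolic rescalings of $g(t)$ at scales tending to zero. A \emph{limit} is a pointed Gromov--Hausdorff limit $X$ of time slices of such a sequence. We pass to subsequences freely. By Lemma \ref{conc}, limits exist and are noncompact, and the set $S\subset X$ where $\rho$ tends to zero is finite. The convergence is smooth on $X\setminus S$, through embeddings $\psi_i$ of an exhaustion of $X\setminus S$.

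\begin{lem}[Ricci-flat limits]\label{rigid}
Let $X$ be a limit whose scalar curvature vanishes at some point of $X\setminus S$. Then $X$ is a Ricci-flat orbifold, and each point of $S$ has a nontrivial local group. Either $X=C_\Gamma$, or $X$ is flat on no open set and has energy at least $e_0$ (after decreasing $e_0$).
\end{lem}

\begin{proof}
By (C) the flows converge on a backward spacetime neighbourhood of $X\setminus S$, and $R\geq0$ in the limit. Let $X_0$ be the component of $X\setminus S$ containing the given point. The strong maximum principle for $(\partial_t-\Delta)R=2|\Rc|^2$ shows that the limit flow is static and Ricci-flat over $X_0$. We have two-sided volume bounds, a Sobolev inequality and finite energy. By the removable singularity theorem \cite[\S5]{And}, \cite[\S5]{BKN}, $X_0$ has finitely many ends at each point of $S$, and completing each of them by a point gives a smooth orbifold. Fix such an end at $p\in S$, with group $\Gamma$. We show that it fills a punctured neighbourhood of $p$ and that $\Gamma\neq1$.

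A tangent cone $Y$ of $X$ at $p$ is again a limit, say at time $0$. It is flat away from $p$, because $X$ has finite energy, and the chosen end gives a component $Y_0=C_\Gamma\setminus\{0\}$ of $Y\setminus\{p\}$. By (C) there is $D$ such that the flows converge to the static flow on $(Y\setminus B(p,D))\times[-1,0]$. Take the limit at time $-1$ based in $Y_0\setminus B(p,D)$, and let $Y'$ be the component of its regular part containing that set. By the first paragraph and analyticity, $Y'$ completes to a flat orbifold. It contains the end of $C_\Gamma$, so $Y'$ is $C_\Gamma$ minus a finite set.

Fix $y\in Y_0$ with $d(y,p)<c_n$, and let $\nu_i$ be the conjugate heat kernel measures at time $-1$ based at $(\psi_i(y),0)$. If $z\in Y$ is far from $p$, the measure based at $z$ gives a definite mass to $\psi_i(B(z,1))$. By the Lipschitz bound in (D),
\begin{equation}\label{visible}
\nu_i(\psi_i(B(z,1)))\geq c(z)>0.
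\end{equation}
The densities of $\nu_i$ are bounded and points have zero capacity. So there are compactly supported cutoffs $\phi$ on $Y'$, equal to $1$ on any given compact set, with $\limsup_i\int|\nabla\phi|^2d\nu_i$ as small as we like. The Poincar\'e inequality, with \eqref{visible} for one $z\in Y_0$, shows that in the limit all the mass of $\nu_i$ lies on $Y'$.

If the end did not fill a punctured neighbourhood of $p$, then $Y\setminus Y_0$ would contain a ray. For $z$ far along it, \eqref{visible} would place the static ball $B(z,d(z,p)/2)$ inside $Y'$, disjoint from $Y_0\setminus B(p,D)$. The complement of that set in $Y'$ has finite volume, so this is impossible.

Suppose that $\Gamma=1$. The integrand of $\mathcal W$ is at least $|\nabla f|^2-C$ and $\mathcal W\leq0$. Hence the square roots of the densities converge weakly in $W^{1,2}_{loc}(Y')$ to a function in $W^{1,2}(\R^n)$ with unit $L^2$ norm. Lower semicontinuity and the Euclidean logarithmic Sobolev inequality give $\liminf\mathcal W\geq0$. By (D), $\rho\geq c_n>d(y,p)$ at $y$, which contradicts $p\in S$.

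Thus $X_0=X\setminus S$ and $X$ is an orbifold. If it is flat on an open set, it is flat, and Euclidean volume growth makes it a cone. Otherwise, testing $\Delta|\Rm|\geq-C|\Rm|^2$ against $|\Rm|^{n/2-1}$ and using (A) bounds its energy from below.
\end{proof}

\begin{lem}[Static regions]\label{static}
Let $X$ be a Ricci-flat limit at time $0$ with one end, asymptotic to $C_\Gamma$ with $\Gamma\neq1$.
\begin{enumerate}[(a)]
\item $X\setminus S$ is exhausted by compact connected domains $\Omega$ with the following property. There is $c_\Omega>0$ such that, for large $i$, we have $\rho\geq c_\Omega$ on $\psi_i(\Omega)$ at every time at which $\|\psi_i^*g_i(t)-g_X\|_{C^2(\Omega)}\leq c_\Omega$.
\item $\psi_i^*g_i(t)\to g_X$ in $C^\infty_{loc}((X\setminus S)\times(-\infty,0])$, and the slices at bounded nonpositive times converge to $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that slices of a blow-up sequence contain regions converging in $C^2$ to $\{1\leq|x|\leq2\}\subset C_{\Gamma_1}$, with $\Gamma_1\neq1$. By Lemma \ref{rigid} the limit is a cone $C_{\Gamma_2}$. The inclusion of the annulus lifts to a rigid motion of $\R^n$ conjugating $\Gamma_1$ into $\Gamma_2$, and such a motion fixes the origin. Hence $\rho\geq1/2$ on these regions for large $i$.

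To obtain $\Omega$, remove from $X$ small balls about $S$ and a distant part of the end. Each boundary component then has an almost flat collar, to which the previous paragraph applies. Away from these collars the bound on $\rho$ is immediate. This proves (a).

For (b), go backwards from time $0$ for a bounded time, as long as the $c_\Omega$-closeness holds. By (a) and (C) the flows converge smoothly near $\Omega$ on this interval. The limit is static by the strong maximum principle, so the closeness never fails. A limit at any of these times is an orbifold containing $X\setminus S$ isometrically, so it equals $X$.
\end{proof}

\section{An inequality for Ricci-flat bubble trees}\label{trees}

Fix a finite rooted tree. To each vertex $v$ attach a connected Ricci-flat manifold $(N_v,g_v)$. Outside a compact set, $N_v$ consists of an outer end $\{|x_v|>r_0^{-1}\}\subset C_{\Gamma_v}$ and, for each child $v'$ of $v$, an inner end $\{0<|x_v|<r_0\}\subset C_{\Gamma_{v'}}$. All the groups are nontrivial. On each end, $g_v-g_E$ and its scaled derivatives tend to zero like a power of $|x_v|$.

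Given scales $a_v$ with $a_{\rm root}=1$ and $a_{v'}\ll a_v$, glue the $N_v$ by setting $x=a_vx_v=a_{v'}x_{v'}$. The result consists of compact \emph{cores}, \emph{necks} $\{a_{v'}/r_0<|x|<a_vr_0\}$, and the \emph{root end}. On the necks and the root end put $r=|x|$, and on the core of $v$ take $r$ comparable to $a_v$. For a dyadic annulus or a core $A$, let $\|\cdot\|_{m,A}$ be the $C^{m,1/2}$ norm with each derivative weighted by $r$.

We say that metrics $g_i$ on such manifolds $M_i$ \emph{converge to a Ricci-flat tree} if, with $h=g_i-g_E$,
\begin{enumerate}[(T1)]
\item $a_{v'}/a_v\to0$ for each edge, and $a_v^{-2}g_i\to g_v$ in $C^\infty_{loc}(N_v)$;
\item $|\partial^jh|\leq C_jr^{-\gamma-j}$ on the root end, for all $j$ and some $\gamma>n/2$;
\item on the necks, $\lim_{r_0\to0}\limsup_i\big(\sup|h|+\sum_A\|r\partial h\|_{m,A}\big)=0$ for all $m$.
\end{enumerate}
The renormalized Einstein--Hilbert functional (compare \cite{DO,OA2}) is
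\[
E(g)=\lim_{D\to\infty}\Big(\int_{r<D}R\,dV-\int_{r=D}(\partial_bh_{ab}-\partial_ah_{bb})\frac{x^a}{r}\Big).
\]
Its first variation is $-\int\langle\Rc-\frac12Rg,\dot g\rangle$. It is invariant under diffeomorphisms with displacement $O(r^{1-\gamma})$, and it is homogeneous of degree $n-2$ in length. Let $\xi$ be the field $x\cdot\partial_x$, cut off to the root end. The variation $g-\frac12\Lie_\xi g$ is bounded in $L^2$, so $|E(g_i)|\leq C\|\Rc(g_i)\|_2$. We need the following improvement.

\begin{thm}\label{tree}
If $g_i$ converges to a Ricci-flat tree, then $|E(g_i)|\leq o(1)\|\Rc(g_i)\|_{L^2}$.
\end{thm}

\subsection{Linear estimates}
Decrease $\gamma$, so that $n/2<\gamma<n-2$ and (T2) holds with room to spare. Fix a large $m$. For tensors $k$ vanishing at infinity set
\begin{gather*}
\|k\|_\sX=\sup|k|+\sum_A\varpi_A\|r\nabla k\|_{m-1,A},\qquad
\|f\|_\sY=\sum_A\varpi_A\|r^2f\|_{m-2,A},\\
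\|k\|_H=\|r^{-2}k\|_2+\|r^{-1}\nabla k\|_2+\|\nabla^2k\|_2,
\end{gather*}
where $\varpi=r^\gamma$ on the root end and $\varpi=1$ elsewhere. Note that $\|k\|_2\leq C\|k\|_\sX$ and $\|f\|_2\leq C\|f\|_\sY$.

On $\R^n$ we have Rellich's inequality $\|k\|_H\leq C\|\Delta k\|_2$, since $n\geq5$. With $A_j=\{2^j\leq r\leq2^{j+1}\}$, the Newtonian potential and Schauder estimates give
\begin{equation}\label{newton}
\|r\partial k\|_{m-1,A_j}\leq C\sum_l\min\{2^{j-l},2^{(n-2)(l-j)}\}\|r^2\Delta k\|_{m-2,A_l}.
\end{equation}
Suppose that $\|r^2\Delta k\|_{m-2,A_l}\leq\theta\|r\partial k\|_{m-1,A_l}+f_l$ on a neck $j_1\leq l\leq j_2$, with $\theta$ small. Cutting off and absorbing in \eqref{newton}, we get
\begin{equation}\label{neckest}
\|r\partial k\|_{m-1,A_j}\leq C\big(2^{(j_1-j)/2}+2^{(j-j_2)/2}\big)\max_{l=j_1,j_2}\|k\|_{m,A_l}+C\sum_l2^{-|j-l|/2}f_l.
\end{equation}

Let $P_i$ be linear operators on functions or on symmetric $2$-tensors, with scalar elliptic principal part. Assume that $a_v^2P_i$ converges locally to an operator $P_v$ which tends to the Euclidean Laplacian at a power rate on each end. On the necks and the root end, assume that $P_i=\Delta+p_2\partial^2+r^{-1}p_1\partial+r^{-2}p_0$, where
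\[
\lim_{r_0\to0}\limsup_i\Big(\sup_A\|p_2\|_{m-2,A}+\sum_A\|(p_1,p_0)\|_{m-2,A}\Big)=0.
\]
No indicial root lies in $(2-n,0)$, so $P_v:H\to L^2$ is Fredholm \cite{LM}. Its index is zero, since it can be deformed to the rough Laplacian. Choose a complement $\Sigma_v$ of its range consisting of smooth compactly supported sections. Choose also compactly supported linear functionals $\pi_v$ that give coordinates on $\ker P_v$. Put $\Sigma=\bigoplus\Sigma_v$ and $\pi=(\pi_v)$. If the $P_v$ are the Laplacians on functions, then $\Sigma=0$ and $\pi=0$.

\begin{lem}\label{linear}
The following hold for large $i$, with $C$ independent of $i$.
\begin{enumerate}[(a)]
\item For each $f\in\sY$ there is a unique $(k,\sigma)\in\sX\oplus\Sigma$ with $P_ik-\sigma=f$ and $\pi k=0$. It satisfies
\[
\|k\|_\sX+\|\sigma\|_\sY\leq C\|f\|_\sY,\qquad\|k\|_H+\|\sigma\|_2\leq C\|f\|_2.
\]
\item The rough Laplacian of $g_i$ on vector fields has an inverse bounded by $C$, from the norm $\|r^{-1}f\|_\sY+\|\nabla f\|_\sY$ to the norm $\sup r^{-1}|\xi|+\|\nabla\xi\|_\sX$.
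\end{enumerate}
\end{lem}

\begin{proof}
The problems have index zero, so it suffices to prove the estimates. For small $r_0$, the perturbation terms on the necks and the root end can be absorbed in \eqref{newton} and in Rellich's inequality. Together with local elliptic estimates, this bounds either norm of $k$ in terms of $f$, $\sigma$ and lower order norms of $k$ on compact subsets of the $N_v$. So if an estimate in (a) fails, a normalized sequence converges at the vertices to solutions of $P_vk_v=\sigma_v$, $\pi_vk_v=0$, which are not all zero.

For the second estimate, each $k_v$ lies in $H$. Then $(k_v,\sigma_v)=0$ by the choice of $\Sigma_v$ and $\pi_v$, a contradiction. For the first estimate, each $k_v$ is bounded. By \eqref{neckest} it converges to a constant at a power rate along each end, and the constants agree across each neck. At the root end the constant is zero. If the constant at the outer end of $N_v$ is zero, then $k_v=O(r^{-\gamma})$ there, so $k_v\in H$ and $(k_v,\sigma_v)=0$. Descending from the root gives the contradiction.

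For (b), apply \eqref{newton} and \eqref{neckest} to $\partial\xi$. An equivariant field has mean zero on each sphere, so $\partial\xi$ controls $r^{-1}\xi$. In the descent we now meet a harmonic field on $N_v$ which is $O(r)$ on the inner ends and sublinear on the outer end. Since $\Gamma_v$ fixes no nonzero vector, this field decays, and integration by parts shows that it vanishes.
\end{proof}

\subsection{Path selection}
Let $Q=\{L\in\C:\re L>A_0,\ |\operatorname{Im}L|<(\re L)^2\}$, where $A_0$ is large. Let $F(L,z)$ be a bounded holomorphic map on the product of $Q^q$ and a ball. Both $z$ and $F$ may lie in Banach spaces. We say that $F$ \emph{has expansions} if, for each variable $L_e$ and each integer $B\geq0$,
\begin{equation}\label{expansion}
F=\sum_{d=0}^B\sum_{j=0}^{j_d}e^{-dL_e}L_e^jF_{dj}+O\big(e^{-(B+1/2)\re L_e}\big)
\end{equation}
uniformly. Here $j_0=0$, and the $F_{dj}$ are bounded holomorphic maps of the remaining variables. The next statement is the path selection theorem of \cite[\S3.1]{OA2}, in the special case of integer exponents and a single common domain.

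\begin{thm}[\cite{OA2}]\label{path}
Let $z$ be finite-dimensional. Let $F_1,\dots,F_k$ be scalar functions, real at real points, which have expansions, as do all their iterated coefficients. Suppose that finitely many conditions $F_j=0$, $F_j>0$ or $F_j\geq0$ hold along a real sequence on which every $L_e\to\infty$ and $z\to0$. Then they hold along a real analytic path with the same limits, all of whose coordinates are eventually monotone or constant.
\end{thm}

Let $\sT_e$ be translation by $2\pi i$ in $L_e$. Call a bounded holomorphic $F$ \emph{tame} if for all $e$ and $\beta$ there is $N$ such that $(\sT_e-1)^NF=O(e^{-\beta\re L_e})$ uniformly, wherever the left side is defined.

\begin{lem}\label{tame}
A map is tame if and only if it has expansions, and its coefficients are then tame. After increasing $A_0$ and shrinking the ball, tameness is preserved by products, by composition in $z$, and by solving $\Psi(L,z,y)=0$ near a zero at $L=\infty$ where $D_y\Psi$ is invertible.
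\end{lem}

\begin{proof}
A power of $\sT_e-1$ annihilates the sum in \eqref{expansion}, so expansions imply tameness. For the converse write $L=L_e$ and $\ell=\re L$, and apply linear functionals to reduce to scalar $F$. Suppose first that $F$ has polynomial growth and that $(\sT-1)F=O(e^{-\beta\ell})$, with $\beta\notin\mathbb Z$. The functions
\[
c_d(\ell)=\frac1{2\pi i}\int_\ell^{\ell+2\pi i}Fe^{dL}dL\qquad\text{satisfy}\qquad c_d'=\frac{e^{d\ell}}{2\pi i}(\sT-1)F(\ell).
\]
Integrate this from $\infty$ if $d<\beta$, and from a fixed point if $d>\beta$. Since $c_d(\infty)=0$ for $d<0$, Parseval's identity shows that $F-\sum_{0\leq d<\beta}c_d(\infty)e^{-dL}$ is $O(e^{-\beta\ell})$ in $L^2$ on the segments $[\ell,\ell+2\pi i]$. The mean value inequality and $O(\ell^2)$ translations give the pointwise bound $O(\ell^2e^{-\beta\ell})$ on $Q$. Now $\sT-1$ is surjective on finite sums of terms $e^{-dL}L^j$. Repeating the argument $N$ times therefore gives \eqref{expansion}, and $j_0=0$ because $F$ is bounded.

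For $e'\neq e$, choose $N'$ with $(\sT_{e'}-1)^{N'}F=O(e^{-2\beta\re L_{e'}})$. Taking the geometric mean of two bounds shows that $e^{\beta L_{e'}}(\sT_{e'}-1)^{N'}F$ is tame in $L_e$. Its coefficients are then bounded, which says that the $F_{dj}$ are tame.

Products and compositions have expansions by Taylor's formula. For the implicit function, the contraction principle gives a bounded holomorphic solution $y$. Let $y_0$ be the solution for $L_e=\infty$, and let $\Psi_0'$ be $D_y\Psi$ there. The iterates $y_{j+1}=y_j-(\Psi_0')^{-1}\Psi(L,z,y_j)$ have expansions in $L_e$, and $y_j-y=O(e^{-j\ell/2})$.
\end{proof}

\subsection{Einstein necks of complex length}
Given a background connection $\bar\nabla$, put $W(g)=\tr_g(\nabla^g-\bar\nabla)$, and let
\[
P(g)=-2\Rc(g)+\Lie_{W(g)}g
\]
be the Ricci--DeTurck operator. Where $\bar\nabla$ is Euclidean and $g=g_E+h$, we have $P(g)=g^{ab}\partial_a\partial_bh+g^{-1}*g^{-1}*\partial h*\partial h$.

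Put $s=\log|x|\in[-L,L]$, and let $h_l$ be the part of the Cartesian components of $h$ that lies in the spherical harmonics of degree $l$. With $\bar l=l+n-2$, the equation $P(g)=0$ reads
\[
h_l''+(n-2)h_l'-l\bar l\,h_l=f_l,\qquad f=\mathcal Q(h).
\]
Here $\mathcal Q$ is a convergent power series in the $2$-jet of $h$, with no constant or linear term. Its coefficients are independent of $s$ and polynomial on the sphere. Write $h_l=\alpha_l+\beta_l$ and $h_l'=l\alpha_l-\bar l\beta_l$. The \emph{data} $u$ of $h$ are $u_l^+=\alpha_l(L)$ for $l\geq1$ and $u_l^-=\beta_l(-L)$ for $l\geq0$, with norm $\sum(1+l)^{n+2}\|u_l^\pm\|_{L^2}$. Put $\omega(s)=e^{-(\re L-|\re s|)/2}$.

\begin{lem}\label{neckmap}
For small $u$ and large $L$ there is a solution with data $u$ and $\alpha_0(0)=0$, whose $2$-jet is $O(\|u\|\omega)$. It is the only such solution that can be bounded, with $m$ derivatives, by a small multiple of $\omega$. Its restriction $\sN(L,u)$ to the two collars $1\leq L-|s|\leq2$ extends to a tame map with values in the Sobolev space $H^{m+1}$.
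\end{lem}

\begin{proof}
The problem is equivalent to $f=\mathcal Q(h)$, where $h$ is obtained from $f$ by
\begin{equation}\label{integral}
\begin{aligned}
\alpha_l(s)&=e^{l(s-L)}u_l^+-\frac1{l+\bar l}\int_s^Le^{l(s-s')}f_l\,ds'\quad(l\geq1),\qquad
\alpha_0(s)=\frac1{n-2}\int_0^sf_0\,ds',\\
\beta_l(s)&=e^{-\bar l(s+L)}u_l^--\frac1{l+\bar l}\int_{-L}^se^{-\bar l(s-s')}f_l\,ds',
\end{aligned}
\end{equation}
and $h_l''=f_l+l^2\alpha_l+\bar l^2\beta_l$. These formulas make sense on complex contours. We use polygons from $-L$ to $L$ that are symmetric about $0$, pass through $0$, end with the segment $[L-3,L]$, and satisfy
\begin{equation}\label{slope}
|ds|<10\,\omega^{-1/2}\,d\re s.
\end{equation}
Put $\|f\|_{(p)}=\sum_l(1+l)^n\sup_s\omega^{-p}\|f_l(s)\|_{L^2}$. By \eqref{slope}, estimating each mode separately shows that the $2$-jet of $h$ has $\|\cdot\|_{(1)}$ norm at most $C(\|u\|+\|f\|_{(3/2)})$. A product of harmonics $Y_l,Y_{l'}$ with $l\leq l'$ has at most $2l+1$ components. Each has degree at most $2l'$ and norm at most $C(1+l)^{n/2-1}\|Y_l\|_2\|Y_{l'}\|_2$. Hence $\|ff'\|_{(p+p')}\leq C\|f\|_{(p)}\|f'\|_{(p')}$, and $f\mapsto\mathcal Q(h)$ is a contraction of a small ball in $\|\cdot\|_{(3/2)}$, uniformly in the contour. This proves existence and uniqueness. On the two end segments $h$ solves the original elliptic system, so interior estimates bound $\sN$ in $H^{m+1}$.

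The Picard iterates, and hence $\sN$, are holomorphic in $u$ and in the vertices of the polygon. The allowed vertices form a connected open set, and for real vertices $\sN$ depends only on $(L,u)$. So its derivatives with respect to the interior vertices vanish identically. Two polygons with the same $L$ can be subdivided until their vertices have the same real parts, and can then be joined linearly. Thus $\sN$ is a holomorphic function of $(L,u)$ alone. It is defined for all $L\in Q$, because the polygon with vertices $0$, $\pm(L-3-L^{1/3})$, $\pm(L-3)$, $\pm L$ satisfies \eqref{slope}. Indeed, with $\ell=\re L$, its middle edges have slope $O(\ell)$, and $\omega\leq e^{-c\ell^{1/3}}$ on them.

To prove tameness, fix $N$ and let $\ell$ be large. For $\tau\in\{0,1\}^N$ put $L_\tau=L+2\pi i\sum\tau_j$. Use the polygon for $L_\tau$ that leaves $0$ along $N$ edges with displacements $1+2\pi i\tau_j$, and then visits $L_\tau-3-L^{1/3}$, $L_\tau-3$ and $L_\tau$. The exponents in \eqref{integral} are integers, so we may project to $\C/2\pi i\mathbb Z$. There all these polygons have the same vertices, and together they form a path with $2N$ doubled edges.

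Now let $\tau\in\C^N$, and pose \eqref{integral} for functions $f$ on all the edges. Whenever an integral crosses a whole doubled edge of index $j$, give its horizontal and slanted branches the coefficients $1-\tau_j$ and $\tau_j$. The edge containing $s$ keeps the coefficient $1$. For $\tau\in\{0,1\}^N$ this returns $\sN(L_\tau,u)$. On the doubled edges $\omega^{-1/2}\geq e^{(\ell-N)/4}$, so the contraction estimates remain valid for $|\tau_j|\leq e^{\ell/8}$. The output is bounded and holomorphic on this polydisc. Its mixed difference over $\{0,1\}^N$ is $(\sT-1)^N\sN$, which is therefore $O(e^{-N\ell/8})$ by Cauchy's estimate.
\end{proof}

On the root end the same contraction applies with $s\in[0,\infty)$ and $\omega=e^{-\gamma s}$, with every $\alpha_l$ integrated from $\infty$. The small solutions that are $O(r^{-\gamma})$ are thus a holomorphic function of $u^-$.

\subsection{Proof of Theorem \ref{tree}}
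Put $N_i=\|\Rc(g_i)\|_2$. By (T1)--(T3), $\Rc(g_i)\to0$ in $\sY$, so $N_i\to0$ and $E(g_i)\to0$. Suppose, for a contradiction, that $|E(g_i)|\geq cN_i>0$.

\emph{Step 1: Gauge.} Cut each $g_v$ off to $g_E$ far out on its ends, and let $\bar g$ be the resulting metric on $M_i$, with connection $\bar\nabla$. We look for a harmonic map $\exp^{\bar g}\xi:(M_i,g_i)\to(M_i,\bar g)$. Its tension field, transported back along the defining geodesics, is the sum of $\Delta_{g_i}\xi$, a term independent of $\xi$, a linear term and a quadratic remainder. In the norms of Lemma \ref{linear}(b) the remainder has uniform bounds. The two middle terms are as small as we like when the cutoff is far out and $i$ is large, by (T1)--(T3) and $\Rc(g_v)=0$. The contraction principle gives a small solution $\xi$, and the map is a diffeomorphism.

Replace $g_i$ by its push-forward. Then $W(g_i)=0$, so $P(g_i)=-2\Rc(g_i)\to0$ in $\sY$. Apply elliptic regularity and \eqref{neckest} to this equation. They show that a subsequence again converges to a Ricci-flat tree, after linear changes of the neck coordinates which remove the limiting constant part of $h$.

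\emph{Step 2: Finite-dimensional sources.} Lemma \ref{linear}(a) applies to the linearization of $P$ at $g_i$. So we can solve $P(g_i+k_i)=\sigma_i\in\Sigma$ with $\pi k_i=0$ and $\|k_i\|_\sX+\|\sigma_i\|_\sY\to0$. The lemma also applies to the average of the linearizations along the segment from $g_i$ to $g_i^*=g_i+k_i$, which has the same limits $P_v$. This gives $\|k_i\|_H+\|\sigma_i\|_2\leq CN_i$. Hence $\|\Rc\|_2\leq CN_i$ along the segment, and
\[
|E(g_i^*)-E(g_i)|\leq CN_i\|k_i\|_2=o(N_i).
\]
Fix Euclidean norms on the $\Sigma_v$ and put $J=\sum_va_v^{n-4}|\sigma_v|^2$, which is comparable to $\|\sigma\|_2^2$. We have found solutions $g=g_i^*$ of
\begin{equation}\label{conditions}
P(g)=\sigma\in\Sigma,\qquad J\leq CE(g)^2,\qquad0\neq E(g)\to0.
\end{equation}

\emph{Step 3: A tame family.} For each edge $e$ let $B_e$ be a small symmetric matrix commuting with the group of the neck. Let $\Phi_B$ be the diffeomorphism given by $x+\chi B_ex$ on that neck. Here $\chi$ changes from $0$ to $1$ on fixed compact parts of the two adjacent ends, where $\bar\nabla$ is Euclidean and $\Sigma$ vanishes. The metric $\Phi_B^*g_i^*$ solves $P_B(g)=\sigma_i$, where $P_B$ is defined using $\Phi_B^*\bar\nabla$. This connection is analytic in $B$, and it is Euclidean where $\chi=1$. For $\Phi_B^*g_i^*$, the value of $\alpha_0$ at the middle of the neck is $2B_e+B_e^2+o(1)$. Choose $B=B_i\to0$ so that all these values vanish.

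Now take $r_0$ small, and define $L_e$ by $e^{2L_e}=r_0^2a_v/a_{v'}$. By \eqref{neckest}, on each neck $\Phi_{B_i}^*g_i^*$ is the solution given by Lemma \ref{neckmap}. The corresponding statement holds on the root end. Let $K_v\subset N_v$ be the core of $v$, extended to include the adjacent collars of that lemma. Consider the unknowns
\[
y=\big((\tilde g_v)_v,B,\sigma\big),\qquad\tilde g_v\in H^m(K_v).
\]
The metrics $\tilde g_v$ determine data $u$ for all the necks and the root end by a continuous affine map. Define
\[
\Psi(L,y)=\big(P_B(\tilde g_v)-\sigma_v,\ \ (\tilde g_v-g_E)|_{\rm collars}-\sN(L,u)\big)_v\in\bigoplus_vH^{m-2}(K_v)\oplus H^m(\text{collars}).
\]
This map is tame. Its real zeros glue to solutions of $P_B(g)=\sigma$, and our sequence gives zeros $(L_i,y_i)\to(\infty,y_\infty)$.

The derivative of $\sN$ is compact as a map into $H^m$. By interior elliptic estimates, $D_y\Psi(\infty,y_\infty)$ therefore has closed range and finite-dimensional kernel. Project the equation $\Psi=0$ orthogonally to this range and solve. Lemma \ref{tame} gives a tame map $y(L,z)$, with $z$ in the kernel, and $y_i=y(L_i,z_i)$ with $z_i\to0$. For real $(L,z)$ the full equation $\Psi=0$ is the single tame scalar equation $\langle\Psi,\Psi\rangle=0$, where the inner product is extended bilinearly.

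Each $a_v$ is a product of factors $r_0^2e^{-2L_e}$, so $J$ is tame. On a neck, the trace of $P(g)=0$ gives $R=\operatorname{div}W$, so the neck contributes to $E$ only boundary integrals over the $\partial K_v$. The root end contributes a boundary integral and a convergent integral of terms at least quadratic in $h$, which is holomorphic in $u^-$. Thus $E$ also agrees with a tame function on the zeros of $\Psi$.

\emph{Step 4: The path.} Theorem \ref{path} gives a path $(L,z)\to(\infty,0)$ with monotone coordinates on which \eqref{conditions} holds, with $P_B$ in place of $P$. We estimate $\dot E$ along it.

The Bianchi identity, applied to $2\Rc=\Lie_Wg-\sigma$, gives $\Delta W+\Rc(W)=\operatorname{div}\sigma-\frac12d\tr\sigma$. Hardy's inequality $\|r^{-1}W\|_2\leq C\|\nabla W\|_2$ holds uniformly. To see this, descend from the root, using the Euclidean Hardy inequality on the root end and the necks and the Poincar\'e inequality on the cores. Moreover $r^2|\Rc|$ is eventually as small as we like if $r_0$ was chosen small. Pairing the equation with $W$ yields
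\[
\|\Rc\|_2\leq C\|\sigma\|_2\leq C|E|.
\]

By \eqref{expansion} and Cauchy's estimate, $|\dot y|\leq C(|\dot z|+\sum e^{-L_e/2}|\dot L_e|)$. Identify the manifolds along the path by keeping the parent coordinate $x_v$ fixed on each neck and stretching a unit interval in $s$ at its inner end. The variation $\dot h$ solves the linearized equation on the neck. It has size $O(|\dot y|)$ on the outer collar and $O(|\dot y|+|\dot L_e|)$ on the inner one. Rellich's inequality bounds it in $H$, and hence in $L^2$, by $C|\dot y|+C(a_{v'}/a_v)^{n/2-2}|\dot L_e|$. The stretching and the changes of scale below the edge $e$ contribute at most $Ca_{v'}^{n/2}|\dot L_e|$. Altogether,
\[
|\dot E|\leq C\|\Rc\|_2\|\dot g\|_2\leq C|E|\Big(|\dot z|+\sum_ee^{-L_e/2}|\dot L_e|\Big).
\]
The last factor is integrable because the coordinates are monotone. So $\log|E|$ has a finite limit, which contradicts $E\to0$. \qed

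\section{Flows close to a flat cone}\label{cones}

Consider a blow-up sequence $g_i(t)$ and an open interval $I$ with the following property.
\begin{enumerate}
\item[(H)] For some $\Gamma\neq1$ there are embeddings $\psi_i$ of an exhaustion of $C_\Gamma\setminus\{0\}$ such that $\psi_i^*g_i(t)\to g_E$ in $C^\infty_{loc}((C_\Gamma\setminus\{0\})\times I)$.
\end{enumerate}
Below, $I'$ is an arbitrary compact subinterval of $I$, and $i$ is large. By Lemma \ref{rigid}, the slices at times in $I'$ converge to $C_\Gamma$. So $\psi_i(\{|x|=1\})$ bounds a domain $U_i\subset M$ which converges to the unit ball. Its energy is at least $e_0$. Put
\begin{equation}\label{Theta}
\Theta_i(t,r)=\int_{U_i}\min\{|\Rm|,r^{-2}\}^{\frac n2}\,dV_{g_i(t)}.
\end{equation}
For a small constant $\eta<e_0$, define the \emph{bubble size} $\ep_i(t)$ by $\Theta_i(t,\ep_i(t))=\eta$. Then $\ep_i\to0$ uniformly on $I'$.

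Let $p(t)$ minimize $\rho(\cdot,t)$ on $U_i$. Since $\eta<e_0$, we have $\rho(p(t),t)\leq\ep_i(t)$. We write $\theta$ for constants that can be made arbitrarily small by decreasing $\eta$. Then:
\begin{enumerate}
\item[$(*)$] For $t\in I'$ and $\ep_i(t)\leq r\leq1$, the slice $(M,r^{-2}g_i(t),p(t))$ is $\theta$-close to $(C_\Gamma,0)$. The rescaled flow is $\theta$-close in $C^{[1/\theta]}$ to the static one on $\{\theta\leq|x|\leq\theta^{-1}\}\times[-\theta^{-1},0]$.
\end{enumerate}
Indeed, a limit of counterexamples with $\eta\to0$ is flat on an open set, so it is a cone. The bound on $\rho(p(t),t)$ makes the cone singular, and the choice of $p(t)$ makes the base point its vertex. Lemma \ref{static}(b) gives the convergence of the flows. Comparing neighbouring scales shows that the group is always $\Gamma$.

We fix $\eta$ so small, depending only on $g(t)$, that all the constants $\theta$ below are small enough. The goal of this section is the following.

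\begin{prop}[Bubbles keep their size]\label{size}
Assume {\rm(H)}. If $t_i,t_i'\in I'$, $\Theta_i(t_i,r_i)\to\eta$ and $\Theta_i(t_i',r_i')\to\eta$, then $r_i/r_i'\to1$.
\end{prop}

Until the last step of the proof we will mostly work under the extra assumption
\begin{enumerate}
\item[(U)] $\ep_i(t)\leq\eb$ for all $t\in I$, where $\eb=\eb_i\to0$.
\end{enumerate}

\subsection{Coordinates around the bubble}
Fix $n/2<\gamma<a<n-2$.

\begin{lem}\label{coords}
Assume {\rm(H)}.
\begin{enumerate}[(a)]
\item Suppose that $t_i\in I'$, $\ell_i\to0$ and $\ep_i(t)\leq2(\ell_i+|t-t_i|)$ on $I$. For $|t-t_i|\leq4\ell_i$, at points of $U_i$ at distance $d\geq C\ell_i$ from $p(t)$, we have $d^2|\Rm|\leq C\big((\ell_i/d)^{1/2}+d^{1/2}\big)$.
\item Suppose {\rm(U)}. For $t\in I'$ there are time-dependent charts $x$ onto $\{10\eb\leq|x|\leq2\}\subset C_\Gamma$, with $|x|$ comparable to the distance from $p(t)$, in which
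\[
g_i=g_E+k+u,\qquad\partial_tg_i=-2\Rc(g_i)+\Lie_{V+Z}g_i.
\]
The fields $k$ and $V$ lift smoothly to $\{|x|\leq2\}\times I'$ and tend to zero there in $C^\infty$. The metric $g^o=g_E+k$ solves $\partial_tg^o=-2\Rc(g^o)+\Lie_Vg^o$, and $k$, $\partial k$, $V$ vanish at the origin. Finally, $|u|\leq\theta$ and
\begin{equation}\label{decay}
|x|^j|\partial^ju|+|x|^{j+1}|\partial^jZ|\leq C_j(\eb/|x|)^\gamma\qquad\text{for all }j\geq0.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Choose $t_0\in I$ before $I'$. Let $b_i\to0$ so slowly that $b_i$ exceeds $\ep_i$ and the convergence in (H) is uniform for $b_i/10\leq|x|\leq10$. Choose a smooth function $b(t)$ with $\ep_i\leq b\leq b_i$, $|b'|\leq3$ and $b(t_0)=b_i$. In case (a) take $b\leq C\ell_i$ for $|t-t_i|\leq4\ell_i$. In case (b) take $b=\eb$ for $t\geq t_0+b_i$.

\emph{Capping.} By $(*)$ there are almost Euclidean charts at distance about $b$ from $p(t)$, on overlapping time intervals of length about $b^2$. The first can be taken to be $\psi_i^{-1}$. After successive orthogonal changes, consecutive charts differ by at most $\theta b$. A partition of unity in time joins them into one time-dependent chart $y$ with $|\partial_ty|\leq\theta/b$. By $(*)$ the region between this chart and $\partial U_i$ is a product of an interval and $S^{n-1}/\Gamma$.

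Pass to the universal cover. On $b\leq|y|\leq2b$, interpolate the metric and the time vector field to the Euclidean ones of the chart $y$, and fill in a flat ball. Interpolate to the Euclidean metric also between the radii $4$ and $5$, using $\psi_i$. We obtain $\Gamma$-invariant metrics $\hat g(t)$ on $\R^n$ with $\hat g(t_0)=g_E+o(1)$ and
\[
\partial_t\hat g=-2\Rc(\hat g)+e_{\rm in}+e_{\rm out}.
\]
The errors are supported in the two interpolation regions. The tensor $b^2e_{\rm in}$ and any fixed number of its scaled derivatives are at most $\theta$, and $e_{\rm out}\to0$ smoothly.

\emph{The chart.} Solve $\partial_tx=\Delta_{\hat g}x$ with $x(t_0)=\mathrm{id}$. The map $x$ is equivariant, so it sends the centre of the cap to $0$. As long as $h=x_*\hat g-g_E$ is small, $x$ is a diffeomorphism and $\partial_th=P(g_E+h)+e_{\rm in}+e_{\rm out}$. With $\square=\partial_t-g^{ab}\partial_a\partial_b$, we then have $\square|h|^2\leq|e_{\rm in}|+|e_{\rm out}|$, as in \cite{SimonC0}. The barrier $\phi=(1+|x|^2/b^2)^{-a/2}$ satisfies
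\[
\square\phi\geq c(b^2+|x|^2)^{-1}\phi-Cb^{a/2-1}.
\]
Indeed, the spatial part gives the first term because $a<n-2$. The time derivative is $O(\phi/b)$. It is absorbed where $b^2+|x|^2\leq c'b$, and it is $O(b^{a/2-1})$ elsewhere. Since $a>2$, the maximum principle gives
\begin{equation}\label{hsmall}
|h|^2\leq\theta\phi+o(1).
\end{equation}
So $h$ stays small, and $x$ is a chart at all times in $I'$.

\emph{Proof of (a).} On $10b\leq|x|\leq2$, property $(*)$ gives $\square|\Rm|\leq\theta|x|^{-2}|\Rm|$. Since $5/2<n-2$, the function $(b+|x|^2)^{1/2}|x|^{-5/2}+C|x|^{-3/2}$ is a supersolution for large $C$. Here the terms in which $(b+|x|^2)^{1/2}$ is differentiated are $O(|x|^{-7/2})$, and the second summand absorbs them. A fixed multiple of this function dominates $|\Rm|$ on the parabolic boundary, and (a) follows.

\emph{Proof of (b).} Let $k$ solve the same initial value problem as $h$, except that $e_{\rm in}$ is switched off smoothly during $[t_0+b_i,t_0+b_i+\eb^2]$. Then $k$ also satisfies \eqref{hsmall}, so it exists on the whole interval. Interior estimates \cite{SimonC0} show that $k\to0$ smoothly on $\{|x|\leq3\}\times I'$. With $\varrho=\min\{\eb+|x|,1\}$, they also give
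\[
|\partial^jh|+|\partial^jk|\leq\theta\varrho^{-j}\qquad(j\leq2,\ t\geq t_0+b_i).
\]
The difference $u=h-k$ vanishes until time $t_0+b_i$, and afterwards
\[
|\square u|\leq\theta\varrho^{-1}|\partial u|+\theta\varrho^{-2}|u|+|e_{\rm in}|.
\]
For $p=a/\gamma>1$, the term $-c_p|u|^{p-2}|\partial u|^2$ in $\square|u|^p$ absorbs the gradient term. Hence $\square|u|^p\leq\theta\varrho^{-2}|u|^p+C|e_{\rm in}|$. Comparison with $Ce^t\phi$ gives $|u|\leq C(\eb/|x|)^\gamma$. Schauder estimates give \eqref{decay}, with $V=W(g_E+k)$ and $Z=W(g_E+h)-V$.

Finally, compose the chart with the equivariant quadratic polynomial that makes $k$ and $\partial k$ vanish at the origin at each time. It tends to the identity smoothly in space and time, so all the estimates persist. The new field $V$ vanishes at the origin by equivariance.
\end{proof}

\subsection{An almost monotone functional}
Assume (H) and (U). We subtract the outer flow $k$. Let $\chi$ increase from $0$ to $1$ on $20\eb\leq|x|\leq30\eb$, and put
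\[
\tilde g=g_i-\chi k,\qquad\tilde V=(1-\chi)V+Z.
\]
For $|x|\geq30\eb$ these equal $g_E+u$ and $Z$. Cut $u$ and $Z$ off in $1\leq|x|\leq2$, and continue by the flat cone. The integral curves of $\partial_t-\tilde V$ are the worldlines of $M$ for $|x|\leq20\eb$. Following them, we obtain complete metrics on a fixed manifold, Euclidean outside a compact set. After decreasing $\gamma>n/2$ slightly, they satisfy
\begin{equation}\label{approx}
\partial_t\tilde g=-2\Rc(\tilde g)+e,\qquad|e|\leq o(1)(\eb/|x|)^\gamma,\qquad e=0\text{ for }|x|\leq20\eb.
\end{equation}
To check this for $30\eb\leq|x|\leq1$, note that there
\[
e=-2\big[\Rc(g_E+k+u)-\Rc(g_E+k)-\Rc(g_E+u)\big]+\Lie_Vu+\Lie_Zk.
\]
Every term contains both an inner and an outer factor. So \eqref{approx} follows from \eqref{decay} and the bounds $|\partial^jk|\leq o(1)|x|^{2-j}$, $|V|\leq o(1)|x|$. The same bounds give $e=o(1)$ where $\chi$ varies, and the outer cutoff is covered by \eqref{decay} and the decrease of $\gamma$. They also show that $|\Rc(\tilde g)-\Rc(g_i)|=o(1)$ for $|x|\leq2$. In particular $R(\tilde g)\geq-o(1)$, and $\|R(\tilde g)_-\|_{n/2}\to0$.

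From now on, lengths and norms refer to $\eb^{-2}\tilde g$. We keep $t$ for the time in (H), and write $s=\eb^{-2}t$ for the rescaled time. Combine (A) near the bubble with the Euclidean Sobolev and Hardy inequalities outside it. This gives $\|\phi\|_{2n/(n-2)}^2\leq C\int(4|\nabla\phi|^2+R\phi^2)$. By \eqref{bound}, (B) and \eqref{decay}, $R$ is bounded in $L^{2n/(n+2)}$. Hence the noncompact version of Perelman's functional \cite{Has,DO},
\[
\lambda=\inf\Big\{\int4|\nabla w|^2+Rw^2:\ w-1\in C_c^\infty\Big\},
\]
has a unique minimizer $w$. It is positive, depends smoothly on time, and satisfies $\|w-1\|_{2n/(n-2)}\leq C$. In particular $\|w\Xi\|_2\leq C(\|\Xi\|_2+\|\Xi\|_n)$ for every tensor $\Xi$. Put $f=-2\log w$ and $\Rc_f=\Rc+\nabla^2f$. The Euler--Lagrange equation $2\Delta f-|\nabla f|^2+R=0$ implies
\begin{equation}\label{EL}
\operatorname{div}(w^2\Rc_f)=0,\qquad2\tr\Rc_f=R+|\nabla f|^2,\qquad\Delta w^2=w^2\tr\Rc_f,\qquad\lambda=\int Rw.
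\end{equation}
The first variation of $\lambda$ is $-\int\langle\Rc_f,\dot g\rangle w^2$. Set
\[
G(t)=\eb^{-2}\lambda,\qquad D(t)=\eb^{-2}\|w\Rc_f\|_2.
\]
Then on $I'$
\begin{equation}\label{ode}
\frac{dG}{dt}\geq D^2-o(1),\qquad|G|\leq CD.
\end{equation}
The first inequality follows from \eqref{approx}, since the rescaled error is $o(\eb^2)$ in $L^2\cap L^n$. The second follows from the scaling identity
\begin{equation}\label{scaling}
\tfrac{n-2}2\lambda=-\int\big\langle\Rc_f,\ g-\tfrac12\Lie_\xi g\big\rangle w^2,
\end{equation}
which holds for any field $\xi$ equal to $x\cdot\partial_x$ near infinity. Comparison with a Riccati equation on a larger interval now gives $|G|\leq C$ on $I'$ and $\int_{I'}D^2dt\leq C$.

\begin{lem}\label{root}
Assume {\rm(H)} and {\rm(U)}, and let $t_i\in I'$. Every limit $X$ of $(M,\eb^{-2}g_i(t_i),p(t_i))$ is a Ricci-flat orbifold with one end, asymptotic to $C_\Gamma$. For each $r>0$,
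\[
\Theta_i(t_i,r\eb)\to\Theta_X(r):=\int_X\min\{|\Rm|,r^{-2}\}^{n/2}.
\]
If $\Theta_X(r)=\eta$, then $\Theta_X$ is strictly decreasing near $r$.
\end{lem}

\begin{proof}
We have $\int\|w\Rc_f\|_2^2\,ds=\eb^2\int D^2dt\to0$. So there are times $t_i'\in[t_i,t_i+\eb^2]$ at which $\|w\Rc_f\|_2\to0$. On the end of the limit at these times, $w$ converges to a nonnegative solution of $4\Delta w=Rw$ with $w-1\in L^{2n/(n-2)}$, which must be positive. Hence $\Rc_f=0$ there, and \eqref{EL} and $R\geq0$ give $R=0$. Lemmas \ref{rigid} and \ref{static}(b) prove the first assertion. The convergence of $\Theta_i$ follows from (B) near $S$ and from Lemma \ref{coords}(b) on the end. The last assertion holds because a nonflat $X$ has energy at least $e_0>\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{size}}
We argue by induction on a bound $\Lambda'$ for the energy of $U_i$ at times in $I$. There is nothing to prove if $\Lambda'<e_0$. Assume the proposition for the bound $\Lambda'-e_0/2$. In the next three claims we assume (U).

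\begin{claim}\label{claimtree}
If the limit $X$ in Lemma \ref{root} is not flat, then a subsequence of $\eb^{-2}\tilde g(t_i)$ converges to a Ricci-flat tree.
\end{claim}

\begin{proof}
The root is $X\setminus S$, and (T2) follows from \eqref{decay}. By Lemma \ref{root} at a later time and Lemma \ref{static}(b), the flows converge to the static flow on $X\setminus S$ on both sides of $t_i$. Let $p\in S$, and rescale further about $p$ by factors $\delta_i$ that tend to zero sufficiently slowly. The new sequence satisfies (H) on $(-2,2)$, with the nontrivial group of $p$. Its domains have energy at most $\Lambda'-e_0/2$, because $X\setminus S$ has energy at least $e_0$. By the inductive hypothesis it satisfies (U) on $(-1,1)$, where the bound $\eb'$ is twice its bubble size at time $0$. Lemma \ref{root} gives a nonflat Ricci-flat limit at that scale. This is the child attached at $p$.

For the neck use orbifold normal coordinates at $p$ down to radius $\delta_i$, and the chart of Lemma \ref{coords}(b) below it. After an orthogonal change the two charts differ by $o(1)$ at scale $\delta_i$, so a cutoff joins them. The bounds on $k$ and $u$ give (T3), and they allow the embeddings $\psi_i$ to be adjusted to agree with these charts. Repeat the construction at the singular points of each child. The energy drops each time, so the process stops.
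\end{proof}

\begin{claim}\label{claimsmall}
$\int_{I'}D^2dt\to0$. Moreover, $\|\Rc(\eb^{-2}\tilde g)\|_2\leq C\eb^2D$ along any sequence of times in $I'$ all of whose limits are nonflat.
\end{claim}

\begin{proof}
We show that $|G|\leq o(1)D$ uniformly on $I'$. It suffices to do so along a subsequence of an arbitrary sequence of times, with limit $X$.

Suppose that $X$ is flat. In \eqref{scaling} take $\xi$ to be the Euler field of the cone $X$, cut off at distance $\delta$ from the vertex and interpolated to $x\cdot\partial_x$ at distance $1/\delta$. The two fields differ by $O(|x|^{1-\gamma})$. So $g-\frac12\Lie_\xi g$ tends to zero in $L^2\cap L^n$ as $i\to\infty$ and then $\delta\to0$. Hence $|G|\leq o(1)D$.

Suppose that $X$ is not flat. By Claim \ref{claimtree} we may apply Lemma \ref{linear}(a) to $(4\Delta-R)(w-1)=R$, which gives $\|w-1\|_\sX\to0$. Applying it to the third equation in \eqref{EL} gives $\|\nabla^2f\|_2\leq C\|\Rc_f\|_2$. This proves the second assertion. By \eqref{EL} and Theorem \ref{tree},
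\[
|\lambda|\leq|E|+\|R\|_2\|w-1\|_2\leq o(1)\|\Rc\|_2\leq o(1)\eb^2D.
\]

Thus \eqref{ode} improves to $dG/dt\geq K_iG^2-o(1)$ with $K_i\to\infty$. Used on a larger interval, this forces $G\to0$ on $I'$. Integrating \eqref{ode} completes the proof.
\end{proof}

\begin{claim}\label{claimpersist}
Let $t_i,t_i'\in I'$ and $c\eb\leq r_i\leq\eb$, with $\Theta_i(t_i,r_i)\to\eta$. Then $\liminf\Theta_i(t_i',r_i/q)>\eta$ for every $q>1$.
\end{claim}

\begin{proof}
Let $X$ be the limit at the times $t_i$, and let $r=\lim r_i/\eb$. Then $\Theta_X(r)=\eta$, so $\Theta_X(r/q)>\eta$. Choose $\Omega$ as in Lemma \ref{static}, so large that it contributes more than $\eta$ to $\Theta_X(r/q)$. Decrease $c_\Omega$ so that every metric $c_\Omega$-close to $g_X$ has curvature of definite size at some point of $\Omega$. Let $J_i\subset I'$ be the maximal interval about $t_i$ on which $\eb^{-2}\psi_i^*g_i(t)$ is $c_\Omega$-close to $g_X$ in $C^2(\Omega)$.

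By Lemma \ref{static}(a) and (C), at times in $J_i$ every point of $\psi_i(\Omega)$ has a backward parabolic neighbourhood of definite size with bounded geometry. All limits at times in $J_i$ are nonflat. By Lemma \ref{static}(b), so are all limits taken at most $\eb^2$ earlier. Claim \ref{claimsmall} therefore bounds the spatial $L^2$ norm of $\Rc(\eb^{-2}g_i)$ on these neighbourhoods by $C\eb^2(D+o(1))$. The Ricci tensor solves a homogeneous linear parabolic system. Interior estimates and the Cauchy--Schwarz inequality give, for $j\leq2$,
\[
\int_{J_i}\sup_{\psi_i(\Omega)}|\nabla^j\Rc|\,ds\leq C\Big(\int_{I''}\big(D^2+o(1)\big)dt\Big)^{1/2}\to0,
\]
where $I''$ is slightly larger than $I'$. So the metric on $\Omega$ changes by $o(1)$ in $C^2$ during $J_i$. Hence $J_i=I'$, and the claim follows from the choice of $\Omega$.
\end{proof}

It remains to remove (U). We first show that $\ep_i(t)/\ep_i(t')\to1$ uniformly on $I'$. Replacing $I$ by a smaller interval containing $I'$, we may assume that $\sup_I\ep_i\to0$. Fix $\ell_0$ less than $\frac1{100}\operatorname{dist}(I',\partial I)$. If the assertion fails, then subdividing $I'$ gives $q\in(1,2)$ and, along a subsequence, triples $(t,t',\ell)$ with $t\in I'$, $\ell=\ell_0$ and
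\begin{equation}\label{triple}
|t-t'|\leq\ell,\qquad q\,\ep_i(t')\leq\ep_i(t)\leq\ell.
\end{equation}
We improve such a triple by two moves, each of which preserves \eqref{triple}.
\begin{itemize}
\item Suppose that $\ep_i(\tau)>q^8\ep_i(t)$ for some $\tau$ with $|\tau-t|\leq4\ell$. Join $t=\tau_0$ to $\tau=\tau_8$ in eight equal steps, and take the first $j$ with $\ep_i(\tau_j)>q^j\ep_i(t)$. Pass to $(\tau_j,\tau_{j-1},\max\{\ell/2,\ep_i(\tau_j)\})$.
\item Suppose that $\ep_i(\tau)>2(\ell+|\tau-t|)$ for some $\tau\in I$. Pass to $(\tau,t,\ep_i(\tau))$.
\end{itemize}
Each move multiplies $\ep_i(t)$ by at least $q$. So the process stops, and $t$ moves in total by at most $8\ell_0+C_q\sup\ep_i$. We reach a triple $(t_i,t_i',\ell_i)$ to which neither move applies. In particular (U) holds for $|t-t_i|<4\ell_i$, with $\eb=q^8\ep_i(t_i)$.

If $\ell_i\not\to0$, Claim \ref{claimpersist} with $r_i=\ep_i(t_i)$ contradicts \eqref{triple}. If $\ell_i\to0$, rescale about $t_i$ by the length $\sqrt{\ell_i}$. By Lemmas \ref{coords}(a), \ref{rigid} and \ref{static}(b), the new sequence satisfies (H) on $(-4,4)$. It satisfies (U) because $\ep_i(t_i)\leq\ell_i$. By Lemma \ref{coords}(a) and (H), the part of $U_i$ outside the new domain has energy $o(1)$ at these times. So $\Theta_i$ changes by $o(1)$, and Claim \ref{claimpersist} again contradicts \eqref{triple}.

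Thus $\ep_i(t)/\ep_i(t')\to1$. For $t_i$ and $r_i$ as in the proposition, (U) now holds near $I'$ with $\eb=2\ep_i(t_i)$. The strict monotonicity in Lemma \ref{root} gives $r_i/\ep_i(t_i)\to1$. In the same way $r_i'/\ep_i(t_i')\to1$, and the induction is complete. \qed

\section{Proof of results}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
Let $V(t)=\Vol(M,g(t))$. Since $R\geq-C$, it has a limit as $t\to T$.

Suppose first that this limit is zero. As in the volume perturbation lemma of \cite{Martens}, H\"older's inequality gives $-V'\leq C\Lambda^{2/n}V^{1-2/n}$. Integrating back from $T$, we get
\begin{equation}\label{volume}
V(t)\leq C(T-t)^{n/2}.
\end{equation}
The volume bound in Lemma \ref{conc} now gives (ii).

Suppose instead that the limit is positive. By (B) the diameter is bounded below, so Sections \ref{limits} and \ref{cones} apply. Assume that the flow does not extend, and choose $t_j\to T$ and $p_j\in M$ with $|\Rm|(p_j,t_j)\to\infty$. By Lemma \ref{conc}, a subsequence of $(M,g(t_j),p_j)$ converges to a space $(X_T,p)$, smoothly away from finitely many points. The regular part of $X_T$ has finite energy, so the energy of a small punctured ball about $p$ tends to zero with its radius.

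Let $r_k=4^{-k}$. We can therefore choose indices $j(k)$ with the following property. Whenever $k\to\infty$ and $j\geq j(k)$, we have $T-t_j=o(r_k^2)$, and every limit of $(M,r_k^{-2}g(t_j),p_j)$ is flat away from its base point, which lies in $S$. By Lemma \ref{rigid} such a limit is $(C_\Gamma,0)$ with $\Gamma\neq1$. By Lemma \ref{static}(b), the flows $r_k^{-2}g(T+r_k^2t)$ satisfy (H) on $(-\infty,0)$, along a subsequence.

For large $k$ and $j\geq j(k)$, define $\ep_{j,k}$ by
\[
\int_{B_{t_j}(p_j,r_k)}\min\{|\Rm|,\ep_{j,k}^{-2}\}^{\frac n2}\,dV=\eta,
\]
where the curvature and the volume are those of $g(T-r_k^2)$. Consider any sequence as above with $j\geq\max\{j(k),j(k+1)\}$. The balls $B_{t_j}(p_j,r_k)$ and $B_{t_j}(p_j,r_{k+1})$ differ from the domain in \eqref{Theta} by sets whose energy tends to zero at the rescaled times $-1$ and $-1/16$. So $\ep_{j,k}/r_k\to0$, and Proposition \ref{size} gives $\ep_{j,k+1}/\ep_{j,k}\to1$. The sequence was arbitrary. Hence there is $k_0$ such that, for each $k\geq k_0$ and all large $j$,
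\[
\ep_{j,k}\leq4^{-k}\qquad\text{and}\qquad\ep_{j,k}\leq2\ep_{j,k+1}.
\]
It follows that $\limsup_j\ep_{j,k_0}\leq2^{k-k_0}4^{-k}$ for every $k\geq k_0$, so $\ep_{j,k_0}\to0$. On the other hand, $\eta<e_0$ implies that $\ep_{j,k_0}^{-2}\leq\max_M|\Rm|(\cdot,T-r_{k_0}^2)$, and this bound is finite and independent of $j$. This contradiction proves (i). The two alternatives clearly exclude each other. \qed

In odd dimensions the proof can stop as soon as (H) is obtained. There $\Gamma=\{\pm1\}$, and $\partial U_i=\mathbb{RP}^{n-1}$ cannot bound, because its Euler characteristic is odd. In particular, Theorem \ref{path} is needed only when $n$ is even.

\subsection{Proof of Corollary \ref{cor}}
If the flow does not extend, the preceding proof gives \eqref{volume}. This excludes (a). In case (b), $V'\geq-aV/(T-t)$ gives $V\geq c(T-t)^a$, which contradicts \eqref{volume}. For (c), note that once $V(t)$ is small, the last term in (A) can be absorbed for every $\phi$. Then $-4\Delta+R$ is a positive operator, and so is the conformal Laplacian $-\frac{4(n-1)}{n-2}\Delta+R$. Hence $g(t)$ is conformal to a metric of positive scalar curvature. \qed

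\end{document}
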